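\documentclass{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\rS}{\mathrm{S}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Fid}{\operatorname{Fid}}
\newcommand{\BSS}{\mathrm{BSS}}
\newcommand{\QMA}{\mathrm{QMA}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
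\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title[A sharp de Finetti theorem and the spectral norm]{A sharp de Finetti theorem for symmetric tensors\\ and estimation of the spectral norm in time $\exp(n^{\varepsilon})$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the $d$-mode marginal of a symmetric $K$-mode state on $\C^n$ has fidelity at least $n^{-2d/\lfloor\log_d K\rfloor}$ with a mixture of symmetric product states. For $d\le K\le\sqrt n$ the exponent is optimal up to an absolute constant factor. In particular, $K=n^{\varepsilon}$ modes give a fidelity that does not depend on $n$. We deduce that the best separable state problem on $\C^n\otimes\C^n$, with completeness $1$ and soundness $\delta$, can be solved in time $\exp(\tilde O(n^{4/\log_2(1/\delta)}))$. The best earlier bound was $\exp(\tilde O(\sqrt n))$ for every fixed $\delta$. Similar results hold for any constant completeness, and for the spectral norm of a tensor measured against the norm of a flattening. We also show that two unentangled $m$-qubit proofs with soundness $2^{-\Omega(m/\log m)}$ can be replaced by a single proof of polynomial length.
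\end{abstract}

\section{Introduction}\label{sec:intro}
The spectral norm of a tensor is the maximum modulus of the associated multilinear form on unit vectors. In quantum physics it determines the geometric measure of entanglement. For three or more modes its computation is NP-hard \cite{HL13}. Friedland and Wang \cite{FW20} showed that for symmetric tensors in a fixed number $n$ of variables it can be approximated in time polynomial in the number of modes. Their running time is exponential in $n$. This paper is about the dependence on $n$.

The simplest upper bound for the spectral norm of a tensor $\cT$ is the operator norm of a flattening of $\cT$. A basic problem is to decide whether this bound is close to the truth or far from it. For a positive semidefinite operator $M$ on $\C^{n_1}\otimes\cdots\otimes\C^{n_d}$ let
\begin{equation}\label{defh}
h(M)=\max\{\x^*M\x:\ \x=\x_1\otimes\cdots\otimes\x_d,\ \|\x_1\|=\cdots=\|\x_d\|=1\}.
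\end{equation}
If $\bF$ is the flattening of a $(d+1)$-mode tensor $\cT$ along its last mode, then $\|\cT\|_\sigma^2=h(\bF^*\bF)$. We are thus led to the \emph{best separable state} problem $\BSS(c,\delta)$:
\begin{center}
given $0\preceq M\preceq\Id$, distinguish the case $h(M)\ge c$ from the case $h(M)\le\delta$.
\end{center}
The constants $c$ and $\delta$ are called completeness and soundness. Harrow and Montanaro \cite{HM13} related this problem to many others, among them the power of unentangled quantum proofs.

Let $d=2$ and $n_1=n_2=n$. A search over a net takes time $\exp(O(n))$. Barak, Kothari and Steurer \cite{BKS17} obtained time $\exp(\tilde O(\sqrt n))$ for $c=1$ and fixed $\delta<1$; see also \cite{AHR26}. Jeronimo, Wu and Xu \cite{JWX26} reached the same bound for all fixed $c>\delta$. Faster algorithms are known when $M$ is a one-way LOCC measurement or has bounded Hilbert-Schmidt norm \cite{BCY11,Mal26}. Hopkins and Tiegel \cite{HT26} improved the polynomial approximation factor for the related $2\to4$ norm. To our knowledge, for general $M$ no exponent below $1/2$ was known for any fixed $c$ and $\delta$.

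The same threshold appears in quantum de Finetti theorems. These say that a few modes of a symmetric $K$-mode state on $\C^n$ are close to a separable state. In the trace norm the bound of \cite{CKMR07} is useful for $K\gtrsim n$, and that of \cite{JWX26} for $K\gtrsim\sqrt n$. For smaller $K$ the known results use weaker norms, such as those given by local measurements \cite{BCY11,BH17}. This restriction has a reason: the antisymmetric state shows that for $K\le\sqrt n$ the trace distance need not be small \cite{CSW12}.

Our main result determines how far from separable these marginals can be. Let $\rho$ be the $d$-mode marginal of a symmetric $K$-mode state on $\C^n$. Theorem \ref{main} gives a probability measure $\mu$ on the unit sphere such that
\begin{equation}\label{intromain}
\Fid\Big(\rho,\int\otimes^d(\x\x^*)\,d\mu(\x)\Big)\ge n^{-2d/\lfloor\log_dK\rfloor},
\end{equation}
where $\Fid$ is the fidelity. The theorem also covers all permutation invariant states and all $K$-extendible states. Example \ref{exsharp} shows that the exponent in \eqref{intromain} has the correct order in both $d$ and $K$.

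The theorem has the following consequences.
\begin{enumerate}
\item $\BSS(1,\delta)$ on $\C^n\otimes\C^n$ can be solved in time $\exp(\tilde O(n^{4/\log_2(1/\delta)}))$. The exponent is below $1/2$ as soon as $\delta<2^{-8}$, and it tends to zero with $\delta$. More generally, for every $d$, $c$ and $\varepsilon$ there is a constant $\delta>0$ for which $\BSS(c,\delta)$ on $\otimes^d\C^n$ can be solved in time $\exp(O(n^\varepsilon))$. The same holds for the spectral norm of a tensor with a flattening of norm at most one (Theorem \ref{algo} and Corollary \ref{coralgo}).
\item Two unentangled quantum proofs with $m$ qubits and soundness $2^{-t}$ can be replaced by one proof with $m2^{O(m/t)}$ qubits. Hence $\QMA(2)$ protocols with $t=\Omega(m/\log m)$ decide only problems in $\QMA$ (Theorem \ref{qma}).
\item Every nonzero form of degree $K$ in $n$ variables has a derivative of degree $d$ whose geometric measure of entanglement is at most $2d\log_2n/\lfloor\log_dK\rfloor$ (Corollary \ref{deriv}).
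\end{enumerate}
The tradeoff in (1) is the analog, for the best separable state problem, of the subexponential algorithm of Arora, Barak and Steurer for unique games \cite{ABS15}. Its exponent has the optimal order in $\delta$, unless $\BSS(1,\delta)$ can be solved in time $\exp(O(n^\varepsilon))$ for all $\delta<1$ and $\varepsilon>0$ (Proposition \ref{optimal}).

There are two limitations. We do not improve on the exponent $1/2$ when $\delta$ is close to $c$, and Example \ref{exdet} shows that our test cannot do so. Also, the algorithm decides the problem but does not produce a product vector.

The proof of \eqref{intromain} has two steps. The entropy per mode of a symmetric state lies between $0$ and $\ln n$. So there is a scale $m$ at which $d$ groups of $m$ modes share little information per mode. This is a pigeonhole argument over scales, in the spirit of \cite{ABS15}. It shows that a product state passes $m$ parallel copies of any test accepting $\rho$ with probability that is not too small. The second step returns from $m$ copies of the test to one copy. Inequalities of this kind are called weak multiplicativity. Montanaro \cite{Mon13} proved one for random projections, and Lancien and Winter \cite{LW17} proved one with a rate depending on the dimension. We need a dimension free form and include a complete proof. It combines a reflection inequality, of the type used in \cite{FILS78}, with the chain rule method of Brand\~ao and Harrow \cite{BH16,BH17} and a version of the substate theorem of Jain, Radhakrishnan and Sen \cite{JRS09}.

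The paper is organized as follows. In \S\ref{sec:prelim} we fix the notation and list the facts about entropy that we use. In \S\ref{sec:kron} we prove the inequality for Kronecker products. In \S\ref{sec:marg} we prove the main theorem and apply it to derivatives of forms. In \S\ref{sec:comp} we give the algorithm and the application to quantum proofs. In \S\ref{sec:ex} we give examples which show that the bounds are sharp. Appendices 1 and 2 contain two lemmas needed in \S\ref{sec:kron}.

\section{Spectral norm, entanglement and entropy}\label{sec:prelim}
All vector spaces are finite dimensional complex inner product spaces with fixed orthonormal bases. We write $[d]=\{1,\ldots,d\}$ and assume $d\ge2$. The Hilbert-Schmidt norm of a vector, matrix or tensor is $\|\cdot\|$, and the trace norm is $\|\cdot\|_1$. We write $A\preceq B$ if $B-A$ is positive semidefinite, and $\bar A$ for the entrywise conjugate of $A$.

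Let $\bV=V_1\otimes\cdots\otimes V_d$. The factors $V_i$ are called modes. A \emph{state} on $\bV$ is a positive semidefinite operator of trace one. Its \emph{marginal} on a set of modes is its partial trace over the other modes. A state is \emph{separable} if it is a convex combination of the operators $\x\x^*$, where $\x=\otimes_{i=1}^d\x_i$ is a unit product vector. For $Q\succeq0$, the number $h(Q)$ in \eqref{defh} is the maximum of $\tr\sigma Q$ over the separable states $\sigma$.

Let $Q$ and $Q'$ act on $\otimes_{i=1}^dV_i$ and $\otimes_{i=1}^dV_i'$. Their \emph{Kronecker product} $Q\boxtimes Q'$ is the operator $Q\otimes Q'$, viewed on the $d$-mode space $\otimes_{i=1}^d(V_i\otimes V_i')$. The same notation is used for tensors.

As in \cite{FW20}, $\cT\times\y$ denotes contraction, and the spectral norm of $\cT\in\bV$ is
\[
\|\cT\|_\sigma=\max\{|\cT\times\otimes_{i=1}^d\x_i|:\ \|\x_1\|=\cdots=\|\x_d\|=1\}.
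\]
The geometric measure of entanglement of $\cT\ne0$ is $\eta(\cT)=-\log_2(\|\cT\|_\sigma^2/\|\cT\|^2)$. We identify a symmetric tensor $\cS\in\rS^d\C^n$ with the form $f(\x)=\cS\times\otimes^d\x$, and transfer norms and inner products from tensors to forms. Banach's theorem \cite{Ban38} states that $\|\cS\|_\sigma=\max_{\|\x\|=1}|f(\x)|$.

\begin{lemma}\label{basic}
Let $Q,Q'$ be positive semidefinite operators on $d$-mode spaces.
\begin{enumerate}
\item $h(Q\boxtimes Q')\ge h(Q)h(Q')$ and $h(\bar Q)=h(Q)$. If $Q\ne0$ then $h(Q)>0$.
\item Let $\cT\in\bV\otimes V_{d+1}$, and let $\bF:\bV\to V_{d+1}$ be the flattening $\bF\y=\cT\times\y$. Then $\|\cT\|_\sigma^2=h(\bF^*\bF)$.
\item If $Q$ acts on $\otimes^d\C^n$ and its range lies in $\rS^d\C^n$, then $h(Q)=\max_{\|\x\|=1}(\otimes^d\x)^*Q(\otimes^d\x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Products and conjugates of product vectors are product vectors, and product vectors span the space.

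\noindent (2) Maximize first over the vector in the last mode.

\noindent (3) We have $h(Q)^{1/2}=\max_{\|\y\|=1}\|Q^{1/2}\y\|_\sigma$. Each $Q^{1/2}\y$ is a symmetric tensor, so Banach's theorem applies.
\end{proof}

The entropy, relative entropy and fidelity of states are
\[
H(\rho)=-\tr\rho\ln\rho,\qquad D(\rho\|\sigma)=\tr\rho(\ln\rho-\ln\sigma),\qquad \Fid(\rho,\sigma)=\|\rho^{1/2}\sigma^{1/2}\|_1^2.
\]
The following standard facts can be found in \cite{Wat18}. The entropy of a state on an $N$-dimensional space lies in $[0,\ln N]$. Relative entropy is jointly convex and does not increase under quantum channels. Fidelity does not decrease under them. If $\omega_1,\ldots,\omega_d$ are the one-mode marginals of a $d$-mode state $\omega$, then
\begin{equation}\label{totcor}
D(\omega\|\omega_1\otimes\cdots\otimes\omega_d)=\sum_{i=1}^dH(\omega_i)-H(\omega).
\end{equation}
Alberti's theorem states that
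\begin{equation}\label{alberti}
\Fid(\rho,\sigma)=\inf_{Q\succ0}\,(\tr\rho Q^{-1})(\tr\sigma Q).
\end{equation}
Finally, for every $Q\succ0$,
\begin{equation}\label{gibbs}
\tr\rho\ln Q\le D(\rho\|\sigma)+\ln\tr\sigma Q.
\end{equation}
To see \eqref{gibbs}, measure $\rho$ and $\sigma$ in an eigenbasis of $Q$ and apply Jensen's inequality.

\section{Kronecker products}\label{sec:kron}
In this section we bound $h$ on a Kronecker product. We identify a vector in $U\otimes U'$ with a matrix $X$ whose rows are indexed by the basis of $U$. If $\|X\|=1$, the marginal of this vector on $U$ is $XX^*$.

\begin{lemma}\label{reflect}
Let $R$ and $R'$ be positive semidefinite operators on $\otimes_{i=1}^dU_i$ and $\otimes_{i=1}^dU_i'$. Let $X_i\in U_i\otimes U_i'$ satisfy $\|X_i\|\le1$ for $i\in[d]$, and let $\x$ be the product vector $\otimes_{i=1}^dX_i$. Then
\[
\big(\x^*(R\boxtimes R')\x\big)^2\le\tr\big((\otimes_{i=1}^dX_iX_i^*)R^2\big)\;h(\bar R'\boxtimes R').
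\]
\end{lemma}
\begin{proof}
Let $X$ be the matrix $\otimes_{i=1}^dX_i$, and put $\rho=XX^*$ and $\rho'=X^*X$. The singular value decomposition gives $X=\rho^{1/4}\Omega\rho'^{1/4}$ with a partial isometry $\Omega$. Put $A=\rho^{1/4}R\rho^{1/4}$ and $B=\rho'^{1/4}\bar R'\rho'^{1/4}$. The transpose of $R'$ is $\bar R'$, so
\[
\x^*(R\boxtimes R')\x=\tr(X^*RX\bar R')=\tr(\Omega^*A\Omega B)\le\|A\|\,\|B\|.
\]
For the first factor,
\[
\|A\|^2=\tr\big((\rho^{1/2}R)^2\big)\le\|\rho^{1/2}R\|^2=\tr\rho R^2.
\]
For the second, let $\y$ be the product of the vectors $(X_i^*X_i)^{1/2}\in U_i'\otimes U_i'$. Each of them has norm $\|X_i\|\le1$, and the matrix of $\y$ is $\rho'^{1/2}$. Hence
\[
\|B\|^2=\tr(\rho'^{1/2}\bar R'\rho'^{1/2}\bar R')=\y^*(\bar R'\boxtimes R')\y\le h(\bar R'\boxtimes R').\qedhere
\]
\end{proof}

We will apply this lemma to a long Kronecker product, with $R$ formed from a small random fraction of the factors. The marginals $X_iX_i^*$ are then nearly separable.

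\begin{proposition}\label{kron}
Let $Q_1,\ldots,Q_r$ be positive semidefinite operators on $d$-mode spaces. Then
\[
h(Q_1\boxtimes\cdots\boxtimes Q_r)\le\prod_{j=1}^rh(Q_j^2)^{1/2}.
\]
\end{proposition}
\begin{proof}
Extending the operators by zero, we may assume that they all act on $\otimes^d\C^n$ for some $n\ge2$. We may also assume that $Q_j\ne0$, and after scaling that $h(Q_j^2)=1$ for all $j$. A \emph{word} of length $p$ is a Kronecker product of $p$ operators, each taken from $Q_1,\bar Q_1,\ldots,Q_r,\bar Q_r$. Let $\Lambda$ be the supremum of $h(W)^{1/p}$ over all $p\ge1$ and all words $W$ of length $p$. Then $\Lambda$ is positive, and it is at most the largest operator norm of the $Q_j$. It suffices to show that $\Lambda\le1$.

Fix $\gamma>0$, and let $t$ be given by Lemma \ref{random} of Appendix 1 for $n$ and $\gamma$. Choose a word $W_0$, of length $p_0$, with $h(W_0)^{1/p_0}\ge\Lambda e^{-\gamma/t}$. Let $k$ be a multiple of $p_0$, and let $W$ be the Kronecker power of $W_0$ of length $tk$. Lemma \ref{basic}(1) gives
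\begin{equation}\label{lowW}
h(W)\ge\Lambda^{tk}e^{-\gamma k}.
\end{equation}
Let $X_1,\ldots,X_d\in\otimes^{tk}\C^n$ be unit vectors whose product attains $h(W)$.

Apply Lemma \ref{random} to each $X_i$ and add the $d$ inequalities. We obtain one set $S\subset[tk]$ of size $k$ with the following property. For every $i$, the marginal $\rho_i$ of $X_i$ on the factors in $S$ satisfies $D(\rho_i\|\sigma_i)\le d\gamma k$ for some state $\sigma_i$ which is separable over these $k$ factors. Replace $\sigma_i$ by $\frac12(\sigma_i+n^{-k}\Id)$. The new state is still separable, and it satisfies $\sigma_i\succeq\frac12n^{-k}\Id$. Since the logarithm is operator monotone, $D(\rho_i\|\sigma_i)\le d\gamma k+\ln2$.

View $X_i$ as a matrix whose rows correspond to the factors in $S$. Lemma \ref{smooth} of Appendix 2, with $\theta=1/(2d)$, gives matrices $Y_i$ such that
\begin{equation}\label{Yprop}
\|Y_i\|\le1,\qquad\|X_i-Y_i\|\le\frac1{2d},\qquad Y_iY_i^*\preceq\kappa\sigma_i,
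\end{equation}
where
\[
\kappa=2(2+k\log_2n)\exp\big(4d^2(d\gamma k+2)\big).
\]
The multilinear map $(Z_1,\ldots,Z_d)\mapsto W^{1/2}(\otimes_iZ_i)$ has norm $h(W)^{1/2}$. Let $\y=\otimes_iY_i$. Replacing $X_i$ by $Y_i$ one mode at a time, we get $\|W^{1/2}\y\|\ge\frac12h(W)^{1/2}$. Thus $\y^*W\y\ge h(W)/4$.

Up to the order of the factors, $W=R\boxtimes R'$, where $R$ is the word formed from the factors in $S$. The operator $\bar R'\boxtimes R'$ is a word of length $2(t-1)k$, so $h(\bar R'\boxtimes R')\le\Lambda^{2(t-1)k}$. The state $\otimes_i\sigma_i$ is a convex combination of pure states which are products over all $dk$ factors. The operator $R^2$ is a Kronecker product of operators $Q_j^2$ and $\bar Q_j^2$, and $h$ equals $1$ on each of them. Hence $\tr((\otimes_i\sigma_i)R^2)\le1$. By \eqref{Yprop}, $\tr((\otimes_iY_iY_i^*)R^2)\le\kappa^d$.

Lemma \ref{reflect} and \eqref{lowW} now give
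\[
\tfrac1{16}\Lambda^{2tk}e^{-2\gamma k}\le(\y^*W\y)^2\le\kappa^d\Lambda^{2(t-1)k}.
\]
Divide by $\Lambda^{2(t-1)k}$, take the $2k$-th root and let $k\to\infty$. The result is $\Lambda\le\exp(\gamma+2d^4\gamma)$. Since $\gamma>0$ was arbitrary, $\Lambda\le1$.
\end{proof}

The number $t$ in this proof depends on $n$, but it cancels from the final inequality. For this reason the bound is free of the dimension.

\section{Marginals of symmetric tensors}\label{sec:marg}
We first restate Proposition \ref{kron} in terms of entropy.

\begin{lemma}\label{entropic}
Let $\omega$ be a state on $\bU_1\otimes\cdots\otimes\bU_d$, where $\bU_i=\otimes_{j=1}^rV_{i,j}$. Let $\omega_i$ be its marginal on $\bU_i$, and let $\rho_j$ be its marginal on the $d$-mode space $\otimes_{i=1}^dV_{i,j}$. For each $j$ let $Q_j$ be a positive definite operator on the latter space. Then
\[
\sum_{j=1}^r\big(\tr\rho_j\ln Q_j-\ln h(Q_j)\big)\le2\Big(\sum_{i=1}^dH(\omega_i)-H(\omega)\Big).
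\]
\end{lemma}
\begin{proof}
Put $W=Q_1^{1/2}\boxtimes\cdots\boxtimes Q_r^{1/2}$ and $\tau=\omega_1\otimes\cdots\otimes\omega_d$. The state $\tau$ is separable over the modes $\bU_1,\ldots,\bU_d$. By \eqref{gibbs} and Proposition \ref{kron},
\[
\frac12\sum_{j=1}^r\tr\rho_j\ln Q_j=\tr\omega\ln W\le D(\omega\|\tau)+\ln h(W)\le D(\omega\|\tau)+\frac12\sum_{j=1}^r\ln h(Q_j).
\]
Now use \eqref{totcor}.
\end{proof}

\begin{definition}
A state on $V_1\otimes\cdots\otimes V_d$ is \emph{$K$-extendible} if it is the marginal of a state on $V_1^{\otimes K}\otimes\cdots\otimes V_d^{\otimes K}$ which is invariant under all permutations of the factors within each $V_i^{\otimes K}$.
\end{definition}

Such extensions are the basis of the separability tests of \cite{DPS04}. The following theorem is the main result of the paper.

\begin{theorem}\label{main}
Let $K\ge d\ge2$ and $J=\lfloor\log_dK\rfloor$. Let $\rho$ be a state on a $d$-mode space $\bV$ of dimension $N$. Assume that one of the following holds.
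\begin{enumerate}
\item[(a)] $\rho$ is $K$-extendible.
\item[(b)] $\bV=\otimes^d\C^n$, and $\rho$ is the $d$-mode marginal of a permutation invariant state $\omega$ on $\otimes^K\C^n$.
\end{enumerate}
Put $\Gamma=2\ln N/J$. Then
\begin{enumerate}
\item Every positive definite $Q$ on $\bV$ satisfies $\tr\rho\ln Q\le\ln h(Q)+\Gamma$.
\item There is a separable state $\sigma$ with $\Fid(\rho,\sigma)\ge N^{-2/J}$.
\item Suppose that (b) holds and that the range of $\omega$ lies in $\rS^K\C^n$. Then $\sigma$ can be chosen as a convex combination of the states $\otimes^d(\x\x^*)$ with $\|\x\|=1$. That is, \eqref{intromain} holds.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Put $E=\tr\rho\ln Q-\ln h(Q)$. In both cases we are given a permutation invariant state $\omega$ on $K$ copies of a space $C$. In case (a) it is the extension of $\rho$, and $C=\bV$. In case (b), $C=\C^n$.

For $m\in[K]$ let $ms_m$ be the entropy of the marginal of $\omega$ on $m$ copies of $C$. Then $0\le s_m\le\ln\dim C$, and so
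\[
\sum_{l=0}^{J-1}(s_{d^l}-s_{d^{l+1}})=s_1-s_{d^J}\le\ln\dim C.
\]
Hence there is a power $m$ of $d$ such that $dm\le K$ and $s_m-s_{dm}\le(\ln\dim C)/J$. Take $dm$ copies of $C$ and split them into $d$ groups $\bU_1,\ldots,\bU_d$ of $m$ copies each. We apply Lemma \ref{entropic} to the marginal of $\omega$ on these groups. The right hand side of the lemma is
\begin{equation}\label{rhs}
2dm(s_m-s_{dm})\le\frac{2dm\ln\dim C}{J}.
\end{equation}

In case (b), for each $j\in[m]$ take the $j$-th copy from every group. These $m$ tuples are disjoint and each has marginal $\rho$. Use the operator $Q$ on each of them. We get $mE\le2dm\ln n/J=m\Gamma$.

In case (a), each copy of $C$ consists of the $d$ factors $V_1,\ldots,V_d$. For $a\in[d]$ and $j\in[m]$ form a tuple as follows. For each $i\in[d]$ take the factor $V_i$ from the $j$-th copy in the group $\bU_{i+a}$, where the index is read modulo $d$. These $dm$ tuples use every factor exactly once, and each has one factor in every group. Each has marginal $\rho$, because the extension is invariant under separate permutations of the copies of each $V_i$. Use the operator $Q$ on each tuple. When the modes are ordered by group they undergo a cyclic shift, which does not change $h(Q)$. We get $dmE\le2dm\ln N/J=dm\Gamma$.

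\noindent (2) Consider the function
\[
\phi(\sigma,Q)=\tr\rho\ln Q+1-\tr\sigma Q,
\]
where $\sigma$ is separable and $Q\succ0$. It is affine in $\sigma$ and concave in $Q$, and the separable states form a compact convex set. Since $\ln h(Q)\le h(Q)-1$, part (1) gives $\min_\sigma\phi(\sigma,Q)\le\Gamma$ for every $Q$. By Sion's minimax theorem there is one separable $\sigma$ such that $\phi(\sigma,Q)\le\Gamma$ for all $Q$. Replacing $Q$ by $Q/\tr\sigma Q$ we obtain
\begin{equation}\label{measured}
\tr\rho\ln Q-\ln\tr\sigma Q\le\Gamma\qquad\text{for all }Q\succ0.
\end{equation}
Jensen's inequality gives $\ln\tr\rho Q^{-1}\ge-\tr\rho\ln Q$. Therefore $(\tr\rho Q^{-1})(\tr\sigma Q)\ge e^{-\Gamma}$ for all $Q\succ0$. Now use \eqref{alberti}.

\noindent (3) The range of $\rho$ lies in $\rS^d\C^n$. Let $Q$ be a positive definite operator on $\rS^d\C^n$. Extend it by $\epsilon\,\Id$ on the orthogonal complement, apply part (1), and let $\epsilon\to0$. By Lemma \ref{basic}(3),
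\[
\tr\rho\ln Q\le\ln\max_{\|\x\|=1}(\otimes^d\x)^*Q(\otimes^d\x)+\Gamma.
\]
Repeat the proof of part (2) on the space $\rS^d\C^n$, with $\sigma$ ranging over the convex hull of the states $\otimes^d(\x\x^*)$.
\end{proof}

By the variational formula in \cite{BFT17}, inequality \eqref{measured} says that the measured relative entropy of $\rho$ with respect to $\sigma$ is at most $\Gamma$. All measurements on $\bV$ are allowed here, including entangled ones. For the algorithm we need the following form.

\begin{corollary}\label{tests}
Let $\rho$ and $\Gamma$ be as in Theorem \ref{main}, and let $0\preceq M\preceq\Id$ with $M\ne0$. Then
\[
(\tr\rho M)\ln\frac1{h(M)}\le\Gamma+\ln2.
\]
If $\tr\rho M=1$, then $h(M)\ge e^{-\Gamma}$.
\end{corollary}
\begin{proof}
For $\beta\ge0$ put $Q=\Id+(e^\beta-1)M$. Concavity of the logarithm gives $\ln Q\succeq\beta M$. Theorem \ref{main}(1) yields
\[
\beta\tr\rho M\le\Gamma+\ln\big(1+(e^\beta-1)h(M)\big).
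\]
For the first claim take $e^\beta=1/h(M)$. For the second subtract $\beta$ from both sides and let $\beta\to\infty$.
\end{proof}

We next translate the theorem into the language of forms.

\begin{corollary}\label{deriv}
Let $K\ge d\ge2$ and $J=\lfloor\log_dK\rfloor$.
\begin{enumerate}
\item Let $f$ be a nonzero form of degree $K$ in $n$ variables. The span of the partial derivatives of $f$ of order $K-d$ contains a nonzero form $g$ with $\eta(g)\le2d\log_2n/J$.
\item Let $g_1,\ldots,g_p$ be orthonormal forms of degree $d$ in $n$ variables. Assume that
\[
\sum_{j=1}^p|g_j(\x)|^2>1-n^{-2d/J}\qquad\text{for all }\x\in\C^n\text{ with }\|\x\|=1.
\]
Then the ideal generated by $g_1,\ldots,g_p$ contains all forms of degree $K$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) Let $\cS$ be the tensor of $f$, scaled so that $\|\cS\|=1$, and let $\rho$ be its $d$-mode marginal. The range $\bW$ of $\rho$ is spanned by the contractions of $\cS$ with $K-d$ basis vectors. Up to a constant factor these are the partial derivatives of $f$ of order $K-d$. Let $P$ be the orthogonal projection on $\bW$. Then $\tr\rho P=1$. By Corollary \ref{tests} and Lemma \ref{basic}(3) there is a unit vector $\x$ such that $\cG=P(\otimes^d\x)$ satisfies $\|\cG\|^2\ge n^{-2d/J}$. Since $\|\cG\|_\sigma\ge(\otimes^d\x)^*\cG=\|\cG\|^2$, the form $g$ of $\cG$ has the required property.

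\noindent (2) Suppose not. Then some nonzero form $f$ of degree $K$ is orthogonal to the product of each $g_j$ with each monomial of degree $K-d$. This means that the space $\bW$ of part (1) is orthogonal to $g_1,\ldots,g_p$. The vector $\x$ of part (1) then satisfies
\[
n^{-2d/J}\le\|P(\otimes^d\x)\|^2\le1-\sum_{j=1}^p|g_j(\bar\x)|^2,
\]
which contradicts the assumption.
\end{proof}

Part (2) is an effective Nullstellensatz for systems which are far from having a nontrivial zero. It bounds the level at which the linear tests of \cite{JLV22} certify that a subspace of symmetric tensors is entangled.

\section{Subexponential-time estimation of the spectral norm}\label{sec:comp}
Let $M$ act on $\bV=V_1\otimes\cdots\otimes V_d$, with $0\preceq M\preceq\Id$ and $N=\dim\bV$. For $(j_1,\ldots,j_d)\in[K]^d$ let $M^{(j_1,\ldots,j_d)}$ be the operator on $V_1^{\otimes K}\otimes\cdots\otimes V_d^{\otimes K}$ which acts as $M$ on the $j_i$-th copy of $V_i$, $i\in[d]$, and as the identity on the other factors. Define
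\[
M_K=K^{-d}\sum_{(j_1,\ldots,j_d)\in[K]^d}M^{(j_1,\ldots,j_d)},
\]
and let $\lambda_K(M)$ be the largest eigenvalue of $M_K$. The vectors $\otimes_i(\otimes^K\x_i)$ show that
\begin{equation}\label{hlambda}
h(M)\le\lambda_K(M)\le1.
\end{equation}
The operator $M_K$ commutes with the permutations of the copies of each $V_i$. Averaging the state of a top eigenvector over these permutations, we find a $K$-extendible state $\rho$ with
\begin{equation}\label{lambdarho}
\tr\rho M=\lambda_K(M).
\end{equation}

\begin{theorem}\label{algo}
Fix $d\ge2$ and a rational $c\in(0,1]$. For a rational $\delta\in(0,c)$ put
\[
g=\begin{cases}\ln(1/\delta)&\text{if }c=1,\\ c\ln(1/\delta)-\ln2&\text{if }c<1,\end{cases}
\]
and assume that $g>0$. Let $M$ have Gaussian rational entries, and let $\tau$ be the total bit length of $M$ and $\delta$. Then $\BSS(c,\delta)$ can be decided deterministically in time $N^{O(K)}\tau^{O(1)}$, where
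\[
K\le d\,N^{(2\ln d)/g}.
\]
\end{theorem}
\begin{proof}
Let $J$ be the least integer with $Jg>2\ln N$. It is found by comparing powers of rational numbers. Put $K=d^J$. Since $J\le1+2\ln N/g$, the stated bound on $K$ holds. The algorithm answers ``$h(M)\ge c$'' if and only if $\lambda_K(M)\ge c$.

If $h(M)\ge c$, the answer is correct by \eqref{hlambda}. Conversely, suppose that $\lambda_K(M)\ge c$. Apply Corollary \ref{tests} to the state in \eqref{lambdarho}, and note that $\Gamma=2\ln N/J<g$. If $c=1$, we get $h(M)\ge e^{-\Gamma}>\delta$. If $c<1$, we get
\[
c\ln\frac1{h(M)}\le\Gamma+\ln2<c\ln\frac1\delta,
\]
and again $h(M)>\delta$. So the answer is also correct when $h(M)\le\delta$.

The inequality $\lambda_K(M)<c$ holds if and only if $c\,\Id-M_K$ is positive definite. This is a Hermitian matrix of order $N^K$ with Gaussian rational entries. Its leading principal minors can be computed exactly in time polynomial in its order and in $\tau$.
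\end{proof}

\begin{corollary}\label{coralgo}
The following running times hold, up to a factor polynomial in the bit length of the input.
\begin{enumerate}
\item For fixed $\delta\in(0,1)$, the problem $\BSS(1,\delta)$ on $\C^n\otimes\C^n$ can be solved in time
\[
\exp\big(O(n^{4/\log_2(1/\delta)}\log n)\big).
\]
\item Fix $d\ge2$, rationals $a,\varepsilon\in(0,1]$, and a positive rational $b\le\exp(-3d\ln d/(a^2\varepsilon))$. Let $\cT\in\otimes^{d+1}\C^n$, symmetric or not, have a one-mode flattening of operator norm at most $1$. Then the cases $\|\cT\|_\sigma\ge a$ and $\|\cT\|_\sigma\le b$ can be distinguished in time $\exp(O(n^\varepsilon))$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) Take $d=2$, $N=n^2$ and $c=1$ in Theorem \ref{algo}.

\noindent (2) By Lemma \ref{basic}(2) this is $\BSS(a^2,b^2)$ for $M=\bF^*\bF$, with $N=n^d$. Here
\[
g\ge2a^2\ln(1/b)-\ln2\ge4d\ln d/\varepsilon,
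\]
so that $K\le d\,n^{\varepsilon/2}$.
\end{proof}

Theorem \ref{algo} also allows $\delta$ to depend on $N$. For $\delta=N^{-\varepsilon}$ the number $K$ is bounded and the time is polynomial. For $\delta=N^{-1/\log\log N}$ the time is quasi-polynomial.

The next proposition shows what an improvement in the order of the exponent would entail. Running times are again given up to a factor polynomial in the bit length.

\begin{proposition}\label{optimal}
Suppose that for every rational $\delta\in(0,1)$ the problem $\BSS(1,\delta)$ on $\C^n\otimes\C^n$ can be solved in time $\exp(O(n^{\alpha(\delta)}))$, where $\alpha(\delta)\log(1/\delta)\to0$ as $\delta\to0$. Then it can be solved in time $\exp(O(n^\varepsilon))$ for every $\delta<1$ and every $\varepsilon>0$.
\end{proposition}
\begin{proof}
Let $M'$ be the Kronecker product of $2r$ copies of $M$. If $h(M)=1$ then $h(M')=1$. If $h(M)\le\delta$, then $M^2\preceq M$ and Proposition \ref{kron} give $h(M')\le\delta^r$. The modes of $M'$ have dimension $n^{2r}$. So the time is $\exp(O(n^{2r\alpha(\delta^r)}))$, and $2r\alpha(\delta^r)\to0$ as $r\to\infty$.
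\end{proof}

The test defined by $M_K$ can be performed by a quantum verifier. Recall that in a $\QMA(d)$ protocol a polynomial time quantum verifier receives $d$ unentangled proofs \cite{ABDFS09,HM13}. If $M$ is its acceptance operator on a given input, then its maximal acceptance probability is $h(M)$. The case $d=1$ defines the class $\QMA$.

\begin{theorem}\label{qma}
Fix $d\ge2$. Suppose that a promise problem has a $\QMA(d)$ protocol with $m$ proof qubits in total, completeness $2/3$ and soundness $2^{-t}$. Here $m$ and $t\ge6$ are polynomial time computable functions of the input length $\ell$. Then the problem has a protocol with a single proof of $Km$ qubits, completeness $2/3$ and soundness $1/3$, where $K=d^{\lceil12m/t\rceil}$. In particular, if $m/t=O(\log\ell)$, the problem is in $\QMA$.
\end{theorem}
\begin{proof}
The new proof is a state on $V_1^{\otimes K}\otimes\cdots\otimes V_d^{\otimes K}$, where $V_i$ is the space of the $i$-th original proof. The verifier selects one copy of each $V_i$ uniformly at random and runs the original verifier on the selected copies. Its maximal acceptance probability is $\lambda_K(M)$. Completeness follows from \eqref{hlambda}.

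On a negative input $h(M)\le2^{-t}$, and we may assume $M\ne0$. Apply Corollary \ref{tests} to the state in \eqref{lambdarho}, with $N=2^m$ and $J=\lceil12m/t\rceil$. We obtain
\[
\lambda_K(M)\le\frac{2m/J+1}{t}\le\frac16+\frac16=\frac13.
\]
If $m/t=O(\log\ell)$, then $K$ is polynomial in $\ell$.
\end{proof}

Thus $\QMA(2)=\QMA$ would follow from any method that reduces the soundness to $2^{-\Omega(m/\log m)}$, where $m$ is the length of the resulting proofs.

\section{Examples}\label{sec:ex}
Our examples are built from the antisymmetric state, whose entanglement was studied in \cite{CSW12}. Let $K\ge d$. Let $\cA\in\otimes^K\C^K$ be an antisymmetric tensor of norm one, and let $P_\wedge$ be the orthogonal projection of $\otimes^d\C^K$ on the antisymmetric tensors. For unit vectors $\x_1,\ldots,\x_d$, Hadamard's inequality gives
\[
\|P_\wedge(\x_1\otimes\cdots\otimes\x_d)\|^2=\frac1{d!}\det[\x_i^*\x_j]_{i,j\in[d]}\le\frac1{d!}.
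\]
Hence $h(P_\wedge)=1/d!$.

\begin{example}\label{exsharp}
Let $\cS$ be the Kronecker product of $2L$ copies of $\cA$. The number of copies is even, so $\cS\in\rS^K\C^n$ with $n=K^{2L}$. The range of its $d$-mode marginal $\rho$ lies in the range of the Kronecker product $P$ of $2L$ copies of $P_\wedge$. Proposition \ref{kron} gives $h(P)\le(d!)^{-L}$. Apply the measurement $\{P,\Id-P\}$ and use the monotonicity of the fidelity. For every separable $\sigma$ we obtain
\[
\Fid(\rho,\sigma)\le\tr\sigma P\le(d!)^{-L}\le d^{-dL/2}=n^{-d/(4\log_dK)}.
\]
When $K$ is a power of $d$, this exponent is one eighth of the exponent in \eqref{intromain}.

For arbitrary $n\ge K^2$ take $L=\lfloor\ln n/(2\ln K)\rfloor$ and embed $\C^{K^{2L}}$ in $\C^n$. Then $L\ge\ln n/(4\ln K)$, and $\log_dK\le2J$ with $J=\lfloor\log_dK\rfloor$. So $\Fid(\rho,\sigma)\le n^{-d/(16J)}$. Thus Theorem \ref{main} is sharp, up to an absolute constant in the exponent, whenever $d\le K\le\sqrt n$.

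For $d=2$ the same example shows that the analysis of our algorithm is sharp in this sense. Put $\delta=2^{-L}$. Then $h(P)\le\delta$, while $\lambda_{\lfloor K/2\rfloor}(P)=1$ and $K=n^{1/(2\log_2(1/\delta))}$.
\end{example}

\begin{example}\label{exdet}
Let $d=2$ and $L=1$. Then $\cS$ corresponds to a multiple of the determinant of a $K\times K$ matrix, a form in $n=K^2$ variables. Its derivatives of order $K-2$ span the space of $2\times2$ minors. Every nonzero quadratic form $g$ in this space has $\eta(g)\ge1$, because $h(P)\le1/2$. In particular, the test $\lambda_{K'}$ cannot solve $\BSS(1,1/2)$ with $K'\le\sqrt n/2$. An exponent below $1/2$ for such gaps requires a stronger test.
\end{example}

The following table lists the exponent $\alpha$ in the running time $\exp(\tilde O(n^\alpha))$ for $\BSS(1,\delta)$ on $\C^n\otimes\C^n$.
\begin{center}
\begin{tabular}{|c|c|c|c|c|}\hline
$\delta$&$2^{-8}$&$2^{-12}$&$2^{-16}$&$2^{-40}$\\ \hline
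\cite{BKS17,JWX26}&$1/2$&$1/2$&$1/2$&$1/2$\\ \hline
Corollary \ref{coralgo}&$1/2$&$1/3$&$1/4$&$1/10$\\ \hline
\end{tabular}
\end{center}

\section*{Appendix 1: Random marginals in a fixed dimension}
For a state $\rho$ on $\otimes^k\C^n$ let $E_R(\rho)$ be the minimum of $D(\rho\|\sigma)$ over the states $\sigma$ which are separable over all $k$ factors. The lemma below follows the method of \cite{BH16,BH17}. Its constant $t$ depends on $n$ but not on $k$.

We write $I(A:B)=D(\rho_{AB}\|\rho_A\otimes\rho_B)$ for the mutual information. If $Z$ is classical, $I(A:B\,|\,Z)$ is the average of the mutual information of the conditional states. We use the chain rule, Pinsker's inequality, the bound $I(A:B)\le2\ln\dim A$, and the bound $I(A:Z)\le\ln\dim A$ for classical $Z$ \cite{Wat18}. We also use the Alicki-Fannes inequality \cite{AF04}: if two states on $A\otimes B$ are at distance $\epsilon\le1$ in the trace norm, then their conditional entropies $H(A|B)$ differ by at most
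\[
4\epsilon\ln\dim A-2\epsilon\ln\epsilon-2(1-\epsilon)\ln(1-\epsilon).
\]

\begin{lemma}\label{random}
For every $n\ge2$ and $\gamma>0$ there is an integer $t\ge2$ with the following property. Let $k\ge1$, let $\omega$ be a state on $\otimes^{tk}\C^n$, and let $\omega_S$ be its marginal on a uniformly random set $S$ of $k$ factors. Then $\E\,E_R(\omega_S)\le\gamma k$.
\end{lemma}
\begin{proof}
Fix a measurement $\{E_z\}$ on $\C^n$ with finitely many outcomes whose operators span all $n\times n$ matrices. We first show that there is a constant $C=C(n,\gamma)$ such that
\begin{equation}\label{compare}
I(A:B)\le\gamma/2+C\,I(Z:B).
\end{equation}
Here $A=\C^n$, the system $B$ has any finite dimension, and $Z$ is the outcome of measuring $A$.

Choose matrices $D_z$ such that $Y=\sum_z\tr(E_zY)D_z$ for all $Y$. Put $\Delta=\rho_{AB}-\rho_A\otimes\rho_B$ and $\Delta_z=\tr_A((E_z\otimes\Id)\Delta)$. Then $\Delta=\sum_zD_z\otimes\Delta_z$. Pinsker's inequality gives
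\[
\|\Delta\|_1\le\max_z\|D_z\|_1\sum_z\|\Delta_z\|_1\le\max_z\|D_z\|_1\sqrt{2I(Z:B)}.
\]
Now $I(A:B)$ is the difference of the conditional entropies $H(A|B)$ of $\rho_A\otimes\rho_B$ and $\rho_{AB}$. By the Alicki-Fannes inequality there is $\epsilon_0=\epsilon_0(n,\gamma)>0$ such that $I(Z:B)\le\epsilon_0$ implies $I(A:B)\le\gamma/2$. Since always $I(A:B)\le2\ln n$, inequality \eqref{compare} holds with $C=2\ln n/\epsilon_0$.

Choose an integer $t\ge1+2C\ln n/\gamma$. Let $A_1,\ldots,A_{tk}$ be the factors in a uniformly random order, and let $S$ consist of the first $k$. Let $Z_j$ be the outcome of measuring $A_j$. Write $A_{<j}=A_1\cdots A_{j-1}$ and $Y_l=(Z_{k+1},\ldots,Z_{k+l})$. For every order and every $j\in[k]$, the chain rule gives
\[
\sum_{l=0}^{(t-1)k-1}I(A_{<j}:Z_{k+l+1}\,|\,Y_l)=I(A_{<j}:Y_{(t-1)k})\le k\ln n.
\]
Sum over $j$ and take the expectation over the order. We find an index $l$ with
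\[
\sum_{j=1}^k\E\,I(A_{<j}:Z_{k+l+1}\,|\,Y_l)\le\frac{k\ln n}{t-1}.
\]
Exchanging the factors in positions $j$ and $k+l+1$ preserves the distribution of the order, and it does not affect $A_{<j}$ or $Y_l$. So we may replace $Z_{k+l+1}$ by $Z_j$ in the $j$-th term. Apply \eqref{compare} to the conditional states. This gives
\begin{equation}\label{totsmall}
\E\sum_{j=1}^kI(A_{<j}:A_j\,|\,Y_l)\le\frac{\gamma k}2+\frac{Ck\ln n}{t-1}\le\gamma k.
\end{equation}

Fix the order. Let $p_y$ be the probability that $Y_l=y$, and let $\omega_{S,y}$ and $\omega_{j,y}$ be the conditional states of $S$ and $A_j$. By \eqref{totcor} and the joint convexity of $D$,
\[
\sum_{j=1}^kI(A_{<j}:A_j\,|\,Y_l)=\sum_yp_yD\big(\omega_{S,y}\big\|\otimes_{j=1}^k\omega_{j,y}\big)\ge D\Big(\omega_S\Big\|\sum_yp_y\otimes_{j=1}^k\omega_{j,y}\Big)\ge E_R(\omega_S).
\]
Together with \eqref{totsmall} this proves the lemma.
\end{proof}

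\section*{Appendix 2: From relative entropy to an operator inequality}
The next lemma is a form of the substate theorem of \cite{JRS09}. We can afford a factor logarithmic in the dimension, and this allows a short proof by pinching.

\begin{lemma}\label{smooth}
Let $X$ be a matrix with $\nu$ rows and $\|X\|=1$, and put $\rho=XX^*$. Let $\sigma$ be a state on $\C^\nu$ with $\sigma\succeq\Id/(2\nu)$, and let $\theta\in(0,1)$. Then there is a matrix $Y$ such that $\|Y\|\le1$, $\|X-Y\|\le\theta$ and
\[
YY^*\preceq2(2+\log_2\nu)\exp\Big(\frac{D(\rho\|\sigma)+1}{\theta^2}\Big)\,\sigma.
\]
\end{lemma}
\begin{proof}
Round each eigenvalue of $\sigma$ up to an integer power of $2$. The resulting operator $\hat\sigma$ commutes with $\sigma$, satisfies $\sigma\preceq\hat\sigma\preceq2\sigma$, and has $v\le2+\log_2\nu$ distinct eigenvalues. Let $\Pi_1,\ldots,\Pi_v$ be its spectral projections, and put $\cP(A)=\sum_a\Pi_aA\Pi_a$. The map $\cP$ is an average of $v$ unitary conjugations, one of which is the identity. Hence $\rho\preceq v\cP(\rho)$.

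The operators $\cP(\rho)$ and $\hat\sigma$ commute. Let $p_j$ and $q_j$ be their eigenvalues in a common orthonormal eigenbasis. Since $\cP(\hat\sigma)=\hat\sigma$, monotonicity of the relative entropy gives
\[
\sum_jp_j\ln(p_j/q_j)\le\tr\rho(\ln\rho-\ln\hat\sigma)\le D(\rho\|\sigma).
\]
Each term on the left is at least $-q_j/e$, and $\sum_jq_j\le2$. So the positive terms add up to at most $D(\rho\|\sigma)+1$. Put $\xi=(D(\rho\|\sigma)+1)/\theta^2$. Then the sum of the $p_j$ with $p_j>e^\xi q_j$ is at most $\theta^2$.

Let $G$ be the orthogonal projection on the span of the basis vectors with $p_j\le e^\xi q_j$, and put $Y=GX$. Then $\|Y\|\le1$. Since $\cP(G)=G$,
\[
\|X-Y\|^2=\tr(\Id-G)\rho=\tr(\Id-G)\cP(\rho)\le\theta^2.
\]
Finally,
\[
YY^*=G\rho G\preceq v\,G\cP(\rho)G\preceq ve^\xi\hat\sigma\preceq2ve^\xi\sigma.\qedhere
\]
\end{proof}

\end{document}
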